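\documentclass[reqno,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent$\bullet$ \emph{#1}\par\nopagebreak\smallskip\noindent\ignorespaces}

\begin{document}

\title[Blow-up for the discrete Boltzmann equation]{Finite-time blow-up for partially dissipative hyperbolic systems: the multidimensional discrete Boltzmann equation}
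\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A convex entropy and the coupling condition of Shizuta and Kawashima (1985) give global smooth solutions of a hyperbolic system of balance laws near equilibrium, and the decay of these solutions is now understood sharply. For large data, the familiar obstruction is the formation of shocks. This obstruction is absent from the discrete Boltzmann equation, whose large solutions are known to be global for wide classes of one-dimensional models. Whether the same holds in several dimensions is a question going back to the 1970s. In this paper, we show that in general it does not. Precisely, for every $d\geq2$ we construct a strictly positive, micro-reversible collision kernel on a cube of $\Z^d$ for which the equation has a smooth positive solution that blows up self-similarly. The model has only the physical collision invariants, and it satisfies the $H$-theorem and the Shizuta--Kawashima condition. Consequently, every Maxwellian has smooth, compactly supported perturbations of arbitrarily small relative entropy whose solutions become unbounded in finite time. The proof combines a focusing inequality for averages along rays, which fails on the line, with chains of fast collisions that imitate prescribed irreversible reactions.
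\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem formulation}
We are concerned with large smooth solutions of systems of balance laws
\begin{equation}\label{bal}
\partial_tU+\sum_{i=1}^d\partial_{x_i}F^i(U)=G(U),\qquad (t,x)\in\R_+\times\R^d,
\end{equation}
whose source dissipates a convex entropy but acts on only part of the unknown. If the fluxes are nonlinear, large data may produce shocks in spite of the dissipation; see for instance \cite{Bar}. If the fluxes are linear, there are no shocks, and a smooth solution persists as long as it stays bounded. The question is then whether the conservation laws and the entropy keep it bounded.

The classical system of this kind is the discrete Boltzmann equation. Let $\V\subset\R^d$ be a finite set of velocities. A \emph{reaction} $\Gamma=(a,b\,|\,a',b')$ consists of four distinct elements of $\V$ divided into two pairs; the order of the pairs, and the order within a pair, are ignored. A reaction is a \emph{collision} if it conserves momentum and energy:
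\begin{equation}\label{coll}
a+b=a'+b',\qquad |a|^2+|b|^2=|a'|^2+|b'|^2.
\end{equation}
Given constant rates $A_\Gamma\geq0$, the densities $f=(f_v)_{v\in\V}$ satisfy
\begin{equation}\label{dbe}
\partial_tf_v+v\cdot\nabla f_v=Q_v(f):=\sum_{\Gamma=(v,b\,|\,a',b')}A_\Gamma\,(f_{a'}f_{b'}-f_vf_b),\qquad f|_{t=0}=f_0\geq0.
\end{equation}
This is the \emph{discrete Boltzmann equation} when $A_\Gamma=0$ for all reactions that are not collisions. Each collision has the same rate in both directions (micro-reversibility), which yields the $H$-theorem.

Earlier work on \eqref{bal} and \eqref{dbe} falls into two groups.
\begin{itemize}
\item \textbf{Small data.} Shizuta and Kawashima \cite{SK} introduced the coupling condition now called [SK], with the discrete Boltzmann equation as their application. For systems with a dissipative entropy, this condition gives global smooth solutions near equilibrium, as proved by Hanouzet and Natalini \cite{HN} and by Yong \cite{Y}; see also \cite{KY}, and \cite{Sr} for a theory without entropy. Bianchini, Hanouzet and Natalini \cite{BHN} described the large-time behavior. Critical regularity was reached by Xu and Kawashima \cite{XK}, and an $L^p$ framework by Crin-Barat and Danchin \cite{CD}. Recently, Shou, Xu and Zhang \cite{SXZ} found necessary and sufficient conditions for upper and lower decay bounds. In their theorems the norm that determines the decay rate may be large, but a critical norm must be small.

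\item \textbf{Large data.} The mathematical study of \eqref{dbe} goes back to Godunov and Sultangazin \cite{GS} and to Nishida and Mimura \cite{NM}. In one space dimension, Crandall and Tartar used the $H$-theorem to remove the smallness assumption for the Broadwell model (see \cite{Ta}), and Beale \cite{Be} and Bony \cite{Bo} obtained global bounded solutions for wide classes of models. In several dimensions the problem remained open; see \cite{PI,Ta}. Examples of large growth are due to Illner \cite{Il}, and blow-up is known for the Boltzmann equation with its loss term deleted \cite{IS}. The closest work to ours is that of Bressan and Fonte \cite{BF}. They excluded self-similar blow-up for the planar four-velocity Broadwell model and proposed a scenario for faster blow-up.
\end{itemize}

This leaves a basic question. Do the conservation laws, the $H$-theorem and the [SK] condition imply that positive smooth solutions of \eqref{dbe} are global when $d\geq2$? To our knowledge, no discrete Boltzmann equation was known to have a bounded nonnegative initial datum whose solution blows up.

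\subsection{Presentation of main results}
The answer is negative in every dimension $d\geq2$. We prove in Theorem \ref{thm1} that there are an integer $K$ and rates $A_\Gamma>0$, one for each collision in $\V=\{-K,\dots,K\}^d$, such that \eqref{dbe} has a smooth positive solution
\begin{equation}\label{ss}
f_v(t,x)=\frac1{T-t}\,F_v\Big(-\frac{\bar x}{T-t}\Big),\qquad \bar x=(x_1,x_2),
\end{equation}
in the whole domain of dependence of $(T,0)$. It follows that every Maxwellian has smooth, compactly supported perturbations that blow up in finite time (Theorem \ref{thm2}). A variant of the model satisfies all the structural hypotheses of \cite{SXZ} and blows up in the same way (Theorem \ref{thm3}).

In Section \ref{sec2}, we verify the entropy and [SK] conditions for lattice models.

Section \ref{sec3} contains the mechanism of the singularity. The ansatz \eqref{ss} leads to
\begin{equation}\label{prof}
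\T_vF_v=Q_v(F),\qquad \T_v:=1+(y-\bar v)\cdot\nabla_y ,
\end{equation}
and the inverse of $\T_v$ is the average over the segment joining $\bar v$ to $y$. Suppose that particles of velocity $b$ could be created at any prescribed rate $P_b(y)\geq0$, at the price of destroying ten particles of other velocities. The resulting profile is positive if, along each ray issuing from $b$, creation outweighs destruction. We show that this can be arranged in the plane for six velocities, which we call the \emph{fuel}, by concentrating $P_b$ on thin strips. The rates $P_b$ are supplied by auxiliary species with polynomial profiles, which we call \emph{sensors}. Together they solve an explicit irreversible system, the \emph{reduced system}.

In Section \ref{sec4}, we replace each term of the reduced system by a chain of true collisions. A short-lived \emph{carrier} passes along the chain, takes up fuel, and emits the required particles. The last collision spreads its products over very many velocities. This dilution produces the entropy that makes the chain almost irreversible. A singular perturbation argument then gives an exact solution of \eqref{prof}.

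The main theorems are stated and proved in Section \ref{sec5}. Appendix \ref{appA} collects the properties of $\T_v$.

Some of the ideas come from other subjects. Choosing a blow-up profile first and the nonlinearity afterwards is the strategy of Pierre and Schmitt \cite{PS} for reaction--diffusion systems and of Tao \cite{Tao} for wave systems. Imitating an arbitrary reaction by bimolecular steps that consume fuel and discard waste is familiar in molecular programming \cite{SSW}. The damping of high derivatives by the self-similar flow is a standard tool; see for example \cite{MRRS}.

\medskip
\noindent\textbf{Notations.} We set $\Omega=[-4,4]^2$ and identify $\R^2$ with $\R^2\times\{0\}\subset\R^d$. The projection of $v\in\R^d$ on $\R^2$ is $\bar v$, and $\mathbf e_1,\dots,\mathbf e_d$ is the standard basis. For $g\in C^\infty(\Omega)$, put
\[
[g]_l=\max_{|\alpha|=l}\sup_\Omega|\partial^\alpha g|,\qquad \|g\|_l=\max_{n\leq l}\,[g]_n .
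\]
For a vector-valued function we take the maximum over the components, and real parameters are regarded as constant functions. The space of polynomials of degree at most $n$ on $\R^2$ is $\mathcal P_n$. For $\bar v\in\Omega$, the inverse of $\T_v$ is (see Lemma \ref{lemA})
\[
\I_vg(y)=\int_0^1g\big(\bar v+s(y-\bar v)\big)\,ds .
\]
Constants $C$ are independent of the order $l$ and of the parameter $\eps$ of Section \ref{sec4}. Constants $C_l$ may depend on $l$, but not on $\eps$.

\section{Entropy and [SK] stability condition}\label{sec2}

Let $\one_v$ be the basis vector of $\R^\V$ indexed by $v$. For $\Gamma=(a,b\,|\,a',b')$, put $\gamma_\Gamma=\one_{a'}+\one_{b'}-\one_a-\one_b$. Then
\[
Q(f)=\sum_\Gamma A_\Gamma(f_af_b-f_{a'}f_{b'})\gamma_\Gamma,
\]
and the space of invariants is $\mathcal M=\{\phi\in\R^\V:\phi\cdot\gamma_\Gamma=0\text{ whenever }A_\Gamma>0\}$. The function $\eta(f)=\sum_vf_v(\log f_v-1)$ is strictly convex on $(0,\infty)^\V$ and satisfies
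\[
D\eta(f)\,Q(f)=-\sum_\Gamma A_\Gamma(f_af_b-f_{a'}f_{b'})\log\frac{f_af_b}{f_{a'}f_{b'}}\leq0 .
\]
Hence a positive vector $M$ is a \emph{Maxwellian}, that is, $Q(M)=0$, if and only if $\log M\in\mathcal M$. In that case
\[
DQ(M)\,(D^2\eta(M))^{-1}=-\sum_\Gamma A_\Gamma M_aM_b\,\gamma_\Gamma\otimes\gamma_\Gamma
\]
is symmetric and nonpositive, with kernel $\mathcal M$. The flux matrices and $D^2\eta$ are diagonal. Thus $\eta$ is an entropy in the sense of \cite{KY} and \cite[Definition 2.1]{SXZ}. The stability condition takes the following form.

\begin{defn}
The system \eqref{dbe} satisfies the [SK] condition if no nonzero $\phi\in\mathcal M$ is supported in a hyperplane $\{v\cdot\omega=\lambda\}$, where $\omega\in\mathbb S^{d-1}$ and $\lambda\in\R$.
\end{defn}

Two kinds of collisions are used in this section. An \emph{exchange} swaps one coordinate between two velocities. A \emph{square} has the form $(v+t\mathbf e_i,v-t\mathbf e_i\,|\,v+t\mathbf e_l,v-t\mathbf e_l)$ with $i\neq l$ and $t\neq0$. Part (i) below is of a well-known type (compare \cite{BC}); we include the short proof.

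\begin{lemma}\label{lemSK}
Let $\V=\{-K,\dots,K\}^d$ with $d\geq2$ and $K\geq2$.
\begin{itemize}
\item[(i)] If $A_\Gamma>0$ exactly for the collisions, then $\mathcal M=\operatorname{span}\{1,v_1,\dots,v_d,|v|^2\}$ and {\rm[SK]} holds.
\item[(ii)] If $A_\Gamma>0$ for all reactions, then $\mathcal M=\operatorname{span}\{1\}$ and {\rm[SK]} holds. Moreover, at each Maxwellian $M$, the block $A^i_{1,1}$ of the symmetrized flux on $\mathcal M$ vanishes: $\sum_vv_iM_v\phi_v\psi_v=0$ for $\phi,\psi\in\mathcal M$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\phi\in\mathcal M$. The exchanges show that $\phi(v)=\sum_i\phi_i(v_i)$. The squares with $t=1$ show that the second differences of all the $\phi_i$ equal one constant. This identifies $\mathcal M$. Suppose that $\phi$ is supported in a hyperplane, and choose a coordinate direction transverse to it. On each lattice line in that direction, $\phi$ is a polynomial of degree at most two with at least four zeros. Hence $\phi=0$.

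(ii) Comparing two reactions that differ in one velocity shows that invariants are constant. Maxwellians are then constant in $v$, and $\sum_vv_i=0$.
\end{proof}

The next lemma will allow us to complete a finite model to a full cube. A subset of a finite set $\mathcal W\subset\R^d$ is \emph{closed} if, whenever it contains one pair of a collision in $\mathcal W$, it contains the other pair.

\begin{lemma}\label{lemclos}
Let $1/h_0\in\mathbb N$ and $\mathcal W=h_0\Z^d\cap[-4,4]^d$. Let $\V_0\subset\mathcal W\cap\R^2$ contain $\pm\mathbf e_1$ and $\mathbf e_2$. Then the smallest closed subset of $\mathcal W$ containing $\V_0$ is $h\Z^d\cap[-4,4]^d$ for some $h$ with $1/h\in\mathbb N$.
\end{lemma}

\begin{proof}
By the exchanges, this subset is a product $X_1\times\dots\times X_d$. Each $X_i$ contains $0$, and $X_1$ contains $\pm1$. Let $\xi,\xi'\in X_i$ with $\xi-\xi'\in2h_0\Z$, and let $\zeta\in X_l$ with $l\neq i$ and $|\zeta|+|\xi-\xi'|/2\leq4$. A square gives
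\begin{equation}\label{sq}
\tfrac12(\xi+\xi')\in X_i,\qquad \zeta\pm\tfrac12(\xi-\xi')\in X_l .
\end{equation}
Taking $\zeta=0$, we see that the gaps between consecutive points of $X_i$ are odd multiples of $h_0$, and then that adjacent gaps are equal. So $X_i$ is an arithmetic progression; let $h_i$ be its step. If $\pm h_i\in X_i$, then \eqref{sq} and induction give $X_l\supset h_i\Z\cap[-4,4]$ for every $l\neq i$. This applies first to $i=1$ and then to every $i$. Hence all the steps are equal and each $X_i$ fills $h_1\Z\cap[-4,4]$. Finally, $1\in h_1\Z$.
\end{proof}

\section{Self-similar profiles of a reduced system}\label{sec3}

All velocities in this section are rational points of the unit circle in $\R^2$. The fuel is
\[
\mathcal B=\{\pm p_1,\pm p_2,\pm p_3\},\qquad p_1=(1,0),\quad p_2=(0,1),\quad p_3=(\tfrac35,\tfrac45),
\]
with indices taken modulo $3$. The pair $\pm p_i$ will be consumed in order to produce $\pm p_{i+1}$. Accordingly, we put $\operatorname{ch}(\pm p_i)=\{p_{i+1},-p_{i+1}\}$.

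\subsection{The focusing inequality}

\begin{lemma}\label{lemfoc}
There are polynomials $P_b$, $b\in\mathcal B$, positive on $\Omega$, such that
\begin{equation}\label{foc}
\I_b\Big(P_b-7\sum_{b'\in\operatorname{ch}(b)}P_{b'}\Big)>0\quad\text{on }\Omega\quad\text{for every }b\in\mathcal B .
\end{equation}
\end{lemma}

\begin{proof}
The operator $\I_b$ is bounded for the supremum norm and $\Omega$ is compact. By the Weierstrass theorem, it suffices to find continuous nonnegative functions satisfying \eqref{foc}. Let $L_{bb'}$ be the line through $b$ and $b'$. For small $\delta>0$, set
\[
P_b(y)=\frac1\delta\Big(1-\frac{|y-b|}{\delta}\Big)_+\sum_{b'\in\operatorname{ch}(b)}\Big(1-\frac{\operatorname{dist}(y,L_{bb'})}{\delta^{3/2}}\Big)_+ .
\]
Fix $b\in\mathcal B$ and $y\in\Omega$, and let $\Sigma$ be the segment $[b,y]$. The left-hand side of \eqref{foc} is an average over $\Sigma$. Since $P_b(b)>0$, it is positive if $\Sigma$ meets neither of the discs $B(b',\delta)$, $b'\in\operatorname{ch}(b)$.

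Suppose that $\Sigma$ meets $B(b',\delta)$. Then $\Sigma$ has length at least $\delta$ and makes an angle $O(\delta)$ with $L_{bb'}$. Its initial piece of length $\delta$ lies within $O(\delta^2)$ of $L_{bb'}$, and therefore
\[
\int_\Sigma P_b\geq\tfrac12(1-C\delta^{1/2}).
\]
If $b''\in\operatorname{ch}(b')$, then $b,b',b''$ are three distinct points of a circle, so they are not collinear. Thus $\Sigma$ makes an angle with $L_{b'b''}$ that is bounded below. It meets the strip of half-width $\delta^{3/2}$ around that line in a set of length $O(\delta^{3/2})$. Consequently,
\[
\int_\Sigma P_{b'}\leq C\delta^{1/2}.
\]
This proves \eqref{foc} for small $\delta$.
\end{proof}

\begin{remark}
This is where the dimension enters. On an interval, the analogue of \eqref{foc} at the two endpoints gives $\int P_b>7\sum_{b'\in\operatorname{ch}(b)}\int P_{b'}$, and summing over $b$ gives a contradiction. In the plane, a thin strip has a large integral along its axis and a small integral along transverse lines.
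\end{remark}

\subsection{The reduced system}
Let $\mathcal S$ be a finite set of rational points of the unit circle, disjoint from $\mathcal B$. Its elements are the sensors. Put $\J=\mathcal B\cup\mathcal S$.

\begin{defn}
An \emph{operation} $r$ consists of two distinct sensors $s_r,s_r'$, a vector $e\in\{p_1,p_2,p_3\}$, a target $j\in\J\setminus\{\pm e\}$, and a type, which is \emph{production} or \emph{removal}. Its balance $\gamma_r\in\R^\J$ is
\begin{equation}\label{gam}
\gamma_r=\one_j-7\cdot\one_e-3\cdot\one_{-e}\quad\text{(production)},\qquad
\gamma_r=-\one_j-5\cdot\one_e-2\cdot\one_{-e}\quad\text{(removal)}.
\end{equation}
\end{defn}

The integers in \eqref{gam} are the amounts of fuel used by the chains of Section \ref{sec4}. A finite family of operations, with rates $\bar\kappa_r>0$, defines the reduced system
\begin{equation}\label{red}
\T_jF_j=\sum_r\gamma_{r,j}\,\bar\kappa_rF_{s_r}F_{s'_r},\qquad j\in\J .
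\end{equation}
Its linearization at a solution $\bar F$, with respect to both the profile and the rates, is
\begin{equation}\label{redlin}
\T_ju_j=\sum_r\gamma_{r,j}\,\phi_{r,0}+g_j,\qquad
\phi_{r,0}:=\bar\kappa_r(\bar F_{s_r}u_{s'_r}+u_{s_r}\bar F_{s'_r})+\mu_r\bar F_{s_r}\bar F_{s'_r}.
\end{equation}
The unknowns in \eqref{redlin} are the functions $u_j$ and the real numbers $\mu_r$.

\begin{prop}\label{propred}
The sensors, the operations and the rates can be chosen so that the following holds.
\begin{itemize}
\item[(i)] The system \eqref{red} has a polynomial solution $\bar F$ whose components are positive on $\Omega$.
\item[(ii)] There are an integer $l_0\geq3$ and a linear map $\mathcal R$, assigning to each smooth $g$ a smooth solution $(u,\mu)=\mathcal Rg$ of \eqref{redlin}, such that
\begin{equation}\label{R}
\|\mathcal Rg\|_l\leq C_l\|g\|_l\quad(l\geq2),\qquad
[\mathcal Rg]_l\leq\frac2{l+1}[g]_l+C_l\|g\|_{l-1}\quad(l\geq l_0).
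\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
The proof has three steps.

\step{Step 1: The sensors}
Let $s\neq s'$ and $j$ be sensors, and let $\vartheta\in\R$. We can insert the term $\vartheta F_sF_{s'}$ into the equation of $j$ without changing the equation of any other sensor. To do so, we use a production and a removal with pair $(s,s')$, target $j$ and $e=p_1$, whose rates are positive and differ by $\vartheta$.

Start with any four sensors $\sigma_1,\dots,\sigma_4$, and write $F_i$ for $F_{\sigma_i}$. Give them the equations
\begin{equation}\label{base}
\T_{\sigma_i}F_i=F_1F_2,\qquad
\T_{\sigma_{2+i}}F_{2+i}=2F_1F_{2+i}-(5+\sigma_{2+i}\cdot\mathbf e_i)F_1F_2\qquad(i=1,2).
\end{equation}
In each of these four equations we insert all three terms $F_1F_2$, $F_1F_3$ and $F_1F_4$, with $\vartheta=0$ for those not displayed. A positive solution is
\[
\bar F_1=\bar F_2=1,\qquad \bar F_3=5+y_1,\qquad \bar F_4=5+y_2 .
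\]
The products $\bar F_1\bar F_2$, $\bar F_1\bar F_3$ and $\bar F_1\bar F_4$ form a basis of $\mathcal P_1$.

Suppose that the products $\bar F_s\bar F_{s'}$, $s\neq s'$, of the sensors constructed so far span a space containing $\mathcal P_n$. Let $P\in\mathcal P_n$ be positive on $\Omega$, and let $j$ be a new rational point of the circle. Since $\T_jP\in\mathcal P_n$, we can add the sensor $j$, with profile $P$ and with an equation whose right-hand side involves only earlier sensors. If we add two copies of a basis of $\mathcal P_n$ consisting of polynomials positive on $\Omega$, the products then span a space containing $\mathcal P_{2n}$. After finitely many such additions we can therefore introduce, for each $b\in\mathcal B$, a sensor $\sigma(b)$ whose profile is the polynomial $P_b$ of Lemma \ref{lemfoc}.

\step{Step 2: The fuel}
For $b=\pm p_i$, add a production with pair $(\sigma_1,\sigma(b))$, target $b$, vector $e=p_{i-1}$ and rate $\Lambda$. These six operations do not affect the sensors. The equation of $b\in\mathcal B$ is solved by the polynomial
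\[
\bar F_b=\Lambda\,\I_b\Big(P_b-m_b\sum_{b'\in\operatorname{ch}(b)}P_{b'}\Big)-\I_bR_b,\qquad m_b\in\{3,7\}.
\]
Here $R_b$ is the consumption due to the operations of Step 1, which is independent of $\Lambda$. By \eqref{foc}, we can fix $\Lambda$ so large that every $\bar F_b$ is positive on $\Omega$. This proves (i).

\step{Step 3: The linearized system}
Set $\mu_r=0$, except for the twelve productions with targets $\sigma_1,\dots,\sigma_4$. These twelve numbers contribute an arbitrary $\pi_i\in\mathcal P_1$ to the equation of each $\sigma_i$. The first two equations of \eqref{redlin} become
\[
\T_{\sigma_i}u_i=u_1+u_2+g_i+\pi_i\qquad(i=1,2).
\]
Let $\Pi g=g(0)+y\cdot\nabla g(0)$. For $l\geq2$, the quantity $\max_{2\leq n\leq l}[g]_n$ is a norm on $C^l(\Omega)\cap\ker\Pi$, equivalent to $\|g\|_l$. By \eqref{A1}, the operator $(1-\Pi)\I_{\sigma_i}$ reduces this quantity by a factor of at least $3$. Hence
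\[
u_i=(1-\Pi)\I_{\sigma_i}(u_1+u_2+g_i)\qquad(i=1,2)
\]
is a fixed point equation for a contraction of ratio $2/3$, simultaneously for all $l\geq2$. Its solution satisfies the required equations with $\pi_i=-\T_{\sigma_i}\Pi\I_{\sigma_i}(u_1+u_2+g_i)$.

For $i=3,4$, the equation is $\T_{\sigma_i}u_i=2u_i+\tilde g_i+\pi_i$, where $\tilde g_i$ is determined by $g_i$, $u_1$ and $u_2$. It is solved in the same way. The remaining sensors, in the order of their construction, and then the fuel, are obtained by applying $\I_j$ to known functions. This defines $\mathcal R$ and proves the first estimate in \eqref{R}.

Finally, \eqref{redlin}, \eqref{A1} and the Leibniz rule give
\[
[u]_l\leq\frac1{l+1}\big(C[u]_l+[g]_l\big)+C_l\|(u,\mu)\|_{l-1}.
\]
The second estimate follows when $l\geq3$ and $l+1\geq2C$.
\end{proof}

\section{Realization by collisions}\label{sec4}

The reduced system of Proposition \ref{propred} is fixed from now on. The aim of this section is the following result.

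\begin{prop}\label{propmain}
Let $d\geq2$. There are $h>0$ with $1/h\in\mathbb N$, and $\theta_0>0$, with the following property. Let $\V=h\Z^d\cap[-4,4]^d$, and let $B_\Gamma\in[0,\theta_0]$ be rates on the reactions in $\V$ that are positive on every collision. Then there are rates $A_\Gamma\geq B_\Gamma$, equal to $B_\Gamma$ whenever $\Gamma$ is not a collision, for which \eqref{prof} has a solution $F\in C^\infty(\Omega;(0,\infty)^\V)$.
\end{prop}

\subsection{Chains of collisions}
By \eqref{coll}, four distinct velocities $c$, $q$, $o$ and $c+q-o$ form the collision $(c,q\,|\,o,c+q-o)$ if and only if
\begin{equation}\label{right}
(c-o)\cdot(q-o)=0 .
\end{equation}
In the plane, this means that $o$ lies on the circle with diameter $[c,q]$. If $c\neq q$ are rational, that circle has infinitely many rational points.

\begin{lemma}\label{lemchain}
Let $N\geq1$. To each operation $r$ one can attach a chain of collisions in $\mathbb Q^2\cap\Omega$,
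\begin{equation}\label{chain}
\begin{aligned}
\Gamma_0&=(s_r,s'_r\,|\,c_1,o_0),\\
\Gamma_n&=(c_n,q_n\,|\,c_{n+1},o_n)&&(1\leq n<m),\\
\Gamma_{m,\nu}&=(c_m,q_m\,|\,w_\nu,w'_\nu)&&(1\leq\nu\leq N),
\end{aligned}
\end{equation}
of length $m\leq10$, with the following properties.
\begin{itemize}
\item[(a)] Every $q_n$ belongs to $\J$. We call the $c_n$ carriers. We call $w_\nu$, $w'_\nu$ and those $o_n$ not in $\J$ waste. The carriers and waste velocities of all the chains are pairwise distinct and lie outside $\J$.
\item[(b)] Let $\gamma_{r,n}$ be the restriction to $\J$ of $\gamma_{\Gamma_n}$, or of $\gamma_{\Gamma_{m,\nu}}$ if $n=m$. Then $\sum_{n=0}^m\gamma_{r,n}=\gamma_r$.
\item[(c)] The length $m$, the velocities $q_n$ and the vectors $\gamma_{r,n}$ do not depend on $N$.
\end{itemize}
\end{lemma}

\begin{proof}
We choose the collisions one after another, and call a velocity \emph{new} if it is not in $\J$ and has not yet been used. A \emph{free step} on a pair of distinct rational velocities is a collision of this pair with two new rational outputs. All but finitely many rational points of the circle \eqref{right} give such a step.

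Next we describe a \emph{block} of three collisions. It starts from a carrier $c$, consumes $e$ twice and $-e$ once, and emits a prescribed $o\in\J\setminus\{\pm e\}$. Let $c'$ be a rational point of the circle with diameter $[c,e]$. Let $c''$ be the orthogonal projection of $c'$ on the line through $-e$ and $o$, which is also rational. The block is
\[
(c,e\,|\,c',c+e-c'),\qquad (c',-e\,|\,c'',c'-e-c''),\qquad (c'',e\,|\,c''+e-o,\,o),
\]
and its last carrier is $c''+e-o$. The first two reactions satisfy \eqref{right} by construction. For the third, note that $c''-o$ is parallel to $o+e$, and $(o+e)\cdot(o-e)=0$ because $|o|=|e|=1$.

The five velocities
\[
c',\qquad c+e-c',\qquad c'',\qquad c'-e-c'',\qquad c''+e-o
\]
are affine functions of $c'$. Their linear parts are $I$, $-I$, $\varpi$, $I-\varpi$ and $\varpi$, where $\varpi$ is an orthogonal projection of rank one. All these functions and all their differences are nonconstant, apart from one difference that equals $e-o\neq0$. A nonconstant affine map takes each value at most twice on a circle. So all but finitely many choices of $c'$ give five distinct new velocities.

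For a production, we take a free step on $(s_r,s_r')$ and then three blocks emitting $s_r$, $s'_r$ and $j$. We end with $N$ free steps on the same pair $(c_m,e)$. Here $m=10$. For a removal, we take a free step on $(s_r,s'_r)$, a free step on $(c_1,j)$, and two blocks emitting $s_r$ and $s'_r$, and we end in the same way. Here $m=8$. Counting the inputs and outputs gives \eqref{gam}. Finally, conservation of energy shows that the outputs of step $n$ have squared length at most $n+2\leq12$. They therefore lie in $\Omega$.
\end{proof}

\subsection{The perturbed profile equation}
Let $1/\eps$ be a large integer and $N=\eps^{-6}$. Let $\V_0$ consist of $\J$ and all the carriers and waste velocities. Choose $h_0$ with $1/h_0\in\mathbb N$ and $\V_0\subset h_0\Z^2$, and let $\V$ be the cube given by Lemma \ref{lemclos}. We define $A_\Gamma$ by adding to $B_\Gamma$ the following rates on each chain:
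\[
\bar\kappa_r+\mu_r\ \text{ on }\Gamma_0,\qquad \eps^{-n}\ \text{ on }\Gamma_n\ (1\leq n<m),\qquad \eps^{-m}N^{-1}\ \text{ on }\Gamma_{m,\nu}.
\]
The numbers $\mu_r$ are unknowns. We omit the index $r$ when only one chain is involved, and rescale
\[
F_{c_n}=\eps^nZ_n,\qquad F_{w_\nu}=N^{-1}W_\nu,\qquad F_{w'_\nu}=N^{-1}W'_\nu .
\]
The net fluxes through the steps of a chain are then
\begin{equation}\label{flux}
\begin{aligned}
\Phi_0&=(\bar\kappa_r+\mu_r)\big(F_{s_r}F_{s'_r}-\eps Z_1F_{o_0}\big),\\
\Phi_n&=Z_nF_{q_n}-\eps Z_{n+1}F_{o_n}\qquad(1\leq n<m),\\
\Phi_m&=\frac1N\sum_{\nu=1}^N\Psi_\nu,\qquad \Psi_\nu=Z_mF_{q_m}-\eps^{12-m}W_\nu W'_\nu .
\end{aligned}
\end{equation}
Since $m\leq10$, every reverse flux carries a factor $\eps$. Write $Q^B$ for the operator in \eqref{dbe} with rates $B_\Gamma$. By Lemma \ref{lemchain}(a), the equation \eqref{prof} is equivalent to
\begin{equation}\label{sys}
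\left\{
\begin{aligned}
\T_jF_j&=\textstyle\sum_{r,n}\gamma_{r,n,j}\Phi_{r,n}+Q^B_j&&(j\in\J),\\
\eps^n\T_{c_n}Z_n&=\Phi_{n-1}-\Phi_n+Q^B_{c_n}&&(1\leq n\leq m),\\
\T_{o_n}F_{o_n}&=\Phi_n+Q^B_{o_n}&&(o_n\notin\J),\\
\T_{w_\nu}W_\nu&=\Psi_\nu+NQ^B_{w_\nu},\qquad \T_{w'_\nu}W'_\nu=\Psi_\nu+NQ^B_{w'_\nu}&&(1\leq\nu\leq N),\\
\T_vF_v&=Q^B_v&&(v\in\V\setminus\V_0).
\end{aligned}
\right.
\end{equation}
We require $\theta_0=\theta_0(\eps)$ to be so small that
\begin{equation}\label{theta}
N\theta_0\cdot\#\{\text{reactions in }\V\}\leq\eps .
\end{equation}

Let $U$ be the vector of rescaled unknowns in \eqref{sys}, and put $\bar\Phi_r=\bar\kappa_r\bar F_{s_r}\bar F_{s'_r}$. We define an approximate solution $\bar U$ as follows. On $\J$ it equals $\bar F$. For the carriers, $\bar Z_n=\bar\Phi_r/\bar F_{q_n}$. For a waste velocity $w$ of the chain $r$, the component is $\I_w\bar\Phi_r$. The components outside $\V_0$ are zero. Then $\|\bar U\|_l\leq C_l$, and the components indexed by $\V_0$ have a positive lower bound independent of $\eps$.

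At $(U,\mu)=(\bar U,0)$, all the forward fluxes in a chain equal $\bar\Phi_r$. By Lemma \ref{lemchain}(b) and \eqref{red}, the only errors are the reverse fluxes, the terms $Q^B$, and $\eps^n\T_{c_n}\bar Z_n$.

Write $U-\bar U=(u,z,\omega)$, where $u$ is indexed by $\J$, $z$ by the carriers, and $\omega$ by the other velocities. The linearized forward fluxes are $\phi_0$, defined in \eqref{redlin}, and
\[
\phi_n=\bar F_{q_n}z_n+\bar Z_nu_{q_n}\qquad(1\leq n\leq m).
\]
We consider the linear system
\begin{equation}\label{lin}
\left\{
\begin{aligned}
\T_ju_j&=\textstyle\sum_{r,n}\gamma_{r,n,j}\phi_{r,n}+g_j&&(j\in\J),\\
\eps^n\T_{c_n}z_n&=\phi_{n-1}-\phi_n+g_{c_n}&&(1\leq n\leq m),\\
\T_w\omega_w&=\phi_n+g_w&&(w\text{ a waste velocity of step }n),\\
\T_v\omega_v&=g_v&&(v\in\V\setminus\V_0).
\end{aligned}
\right.
\end{equation}
Although the number of unknowns grows as $\eps\to0$, the number of terms in each equation of \eqref{lin} stays bounded.

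\begin{lemma}\label{lemlin}
There is an integer $k$ such that, for all small $\eps$, the system \eqref{lin} has a linear solution operator $\mathcal R_\eps:g\mapsto(u,z,\omega,\mu)$ on smooth functions, with
\begin{equation}\label{Reps}
\|\mathcal R_\eps g\|_l\leq C_l\|g\|_l\quad(l\geq k),\qquad
[\mathcal R_\eps g]_l\leq C[g]_l+C_l\|g\|_{l-1}\quad(l>k).
\end{equation}
\end{lemma}

\begin{proof}
Call a linear map $L$, which may depend on $\eps$, \emph{tame} if
\[
\|Lg\|_l\leq C_l\|g\|_l\quad(l\geq0),\qquad [Lg]_l\leq C[g]_l+C_l\|g\|_{l-1}\quad(l\geq1).
\]
Sums and compositions of tame maps are tame. So is multiplication by a fixed smooth function. By Lemma \ref{lemA}, the operators $\I_v$ and $(\eps^n\T_{c_n}+\bar F_{q_n})^{-1}$ are tame.

\step{Step 1: Elimination of the carriers}
Put $X=(u,\mu)$. The second line of \eqref{lin} reads
\[
(\eps^n\T_{c_n}+\bar F_{q_n})z_n=\phi_{n-1}-\bar Z_nu_{q_n}+g_{c_n}.
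\]
Solving successively for $n=1,\dots,m$, we obtain $z$ and all the $\phi_n$ as tame functions of $(X,g)$. The last two lines of \eqref{lin} then give $\omega$ as a tame function of $(X,g)$.

Let $z^0$ and $\phi^0$ denote the values obtained for $g=0$, and define
\[
(EX)_j=\sum_{r,n}\gamma_{r,n,j}\big(\phi^0_{r,n}-\phi_{r,0}\big).
\]
The map $E$ is tame. Since $\phi^0_n-\phi^0_{n-1}=-\eps^n\T_{c_n}z^0_n$, it is also small, with the loss of one derivative:
\begin{equation}\label{E}
\|EX\|_{l-1}\leq C_l\,\eps\|X\|_l\qquad(l\geq1).
\end{equation}
By Lemma \ref{lemchain}(b), the first line of \eqref{lin} is the system \eqref{redlin} with source $EX+\tilde g$, where $\tilde g$ is a tame function of $g$. It therefore suffices to solve
\begin{equation}\label{fix}
X=\mathcal KX+\mathcal R\tilde g,\qquad \mathcal K:=\mathcal RE .
\end{equation}

\step{Step 2: Contraction at a high order of regularity}
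By \eqref{R} and the tameness of $E$, we have $[\mathcal KX]_l\leq\frac{C}{l+1}[X]_l+C_l\|X\|_{l-1}$ for $l\geq l_0$. Fix $k\geq l_0$, independently of $\eps$, so that
\begin{equation}\label{K}
[\mathcal KX]_l\leq\tfrac14[X]_l+C_l\|X\|_{l-1}\qquad(l\geq k).
\end{equation}
By \eqref{R} and \eqref{E}, we also have $\|\mathcal KX\|_{k-1}\leq C_k'\eps\|X\|_k$. Consider the norm
\[
|X|_*=[X]_k+(4C_k+1)\|X\|_{k-1},
\]
where $C_k$ is the constant in \eqref{K}. The two estimates give $|\mathcal KX|_*\leq\frac12|X|_*$ for small $\eps$. Hence the iterates $X^{i+1}=\mathcal KX^i+\mathcal R\tilde g$, with $X^0=0$, converge in $C^k$ and satisfy $\|X^i\|_k\leq C_k\|g\|_k$.

For $l>k$, \eqref{K} and \eqref{R} give
\[
\sup_i\,[X^i]_l\leq C[g]_l+C_l\|g\|_{l-1}+C_l\sup_i\|X^i\|_{l-1}.
\]
By induction on $l$, the iterates are bounded in every $C^l$. Their limit is a smooth solution of \eqref{fix} and obeys the bounds \eqref{Reps}. By Step 1, so do $z$ and $\omega$.
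\end{proof}

\subsection{Proof of Proposition \ref{propmain}}
We first solve \eqref{sys} and then prove positivity.

\step{Step 1: Existence of a smooth solution}
Put $Y=(U-\bar U,\mu)$. The system \eqref{sys} is \eqref{lin} with $g=\mathcal N(Y)=\mathcal N_1(Y)+\mathcal N_2(Y)$. Here $\mathcal N_1$ consists of the terms of degree two and three in $Y$ that come from the forward fluxes. The part $\mathcal N_2$ consists of the reverse fluxes, the terms $Q^B$, and the errors $-\eps^n\T_{c_n}\bar Z_n$.

Each component of $\mathcal N$ is a polynomial of degree at most three in $Y$, with smooth coefficients. By \eqref{flux} and \eqref{theta}, the sum of the $C^l$ norms of its coefficients is at most $C_l$ for $\mathcal N_1$, and at most $C_l\eps$ for $\mathcal N_2$. Hence, on the unit ball of $C^k$,
\begin{align*}
\|\mathcal N(Y)\|_k&\leq C_k\big(\eps+\|Y\|_k^2\big),\\
\|\mathcal N(Y)-\mathcal N(Y')\|_k&\leq C_k\big(\eps+\|Y\|_k+\|Y'\|_k\big)\|Y-Y'\|_k .
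\end{align*}
For small $\eps$, Lemma \ref{lemlin} shows that the smooth iterates $Y^{i+1}=\mathcal R_\eps\mathcal N(Y^i)$, with $Y^0=0$, stay in a ball $\|Y\|_k\leq C\eps$ and converge in $C^k$.

When $l$ derivatives are applied to $\mathcal N(Y)$, the coefficient of the derivatives of $Y$ of order $l$ is the Jacobian $D_Y\mathcal N$. On the ball above, this Jacobian is $O(\eps)$. Thus \eqref{Reps} gives
\[
[Y^{i+1}]_l\leq C\eps[Y^i]_l+C_l\big(1+\|Y^i\|_{l-1}\big)^3\qquad(l>k),
\]
with $C$ independent of $l$. If $C\eps\leq\frac12$, induction on $l$ bounds the iterates in every $C^l$. Their limit is a smooth solution of \eqref{sys} with $\|U-\bar U\|_k+|\mu|\leq C\eps$.

\step{Step 2: Positivity}
For small $\eps$, we have $\bar\kappa_r+\mu_r>0$, and $F_v>0$ on $\Omega$ for every $v\in\V_0$. Moreover, $\|F\|_0\leq C$. For $v\notin\V_0$, the equation reads
\[
\T_vF_v+\beta_vF_v=G_v,\qquad \beta_v=\sum_{\Gamma=(v,b\,|\,a',b')}B_\Gamma F_b,\qquad G_v=\sum_{\Gamma=(v,b\,|\,a',b')}B_\Gamma F_{a'}F_{b'} .
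\]
By \eqref{theta}, we may assume $\|F\|_0\sum_\Gamma B_\Gamma\leq\frac14$, so that $|\beta_v|\leq\frac14$. At a minimum point of $F_v$, Lemma \ref{lemA}(ii) gives
\begin{equation}\label{minp}
(1+\beta_v)F_v\geq G_v .
\end{equation}
Suppose that $\min_{v,y}F_v(y)=-\rho<0$. Then the minimum is attained at some $v\notin\V_0$, and $G_v\geq-\rho/4$. So \eqref{minp} gives $-\frac34\rho\geq-\frac14\rho$, which is impossible. Hence $F\geq0$.

Let $(v,b\,|\,a',b')$ be a collision in $\V$ such that $F_{a'}$ and $F_{b'}$ are positive on $\Omega$. If $v\notin\V_0$, then $G_v>0$ on $\Omega$, because this collision has a positive rate. By \eqref{minp}, $F_v>0$ on $\Omega$. The set of velocities with everywhere positive profile therefore contains $\V_0$ and is closed. By the definition of $\V$, it is all of $\V$.

None of the smallness conditions on $\eps$ depends on $\V$ or on the rates $B_\Gamma$, provided \eqref{theta} holds. We fix such an $\eps$, then $\V$, and then $\theta_0$. This completes the proof.\hfill$\Box$

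\section{Finite-time blow-up}\label{sec5}

We recall the local theory of \eqref{dbe}, which follows by integration along characteristics. A smooth positive datum, bounded with all its derivatives, has a unique smooth solution that is bounded on compact time intervals. This solution is positive and is defined on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\|f(t)\|_{L^\infty}\to\infty$ as $t\to T^*$.

\begin{theorem}[Self-similar blow-up]\label{thm1}
Let $d\geq2$. There are an integer $K\geq4$ and rates $A_\Gamma$ on $\V=\{-K,\dots,K\}^d$, positive on all collisions and zero on all other reactions, with the following properties.
\begin{itemize}
\item[(i)] The collision invariants are spanned by $1,v_1,\dots,v_d,|v|^2$. The system has an entropy and satisfies the {\rm[SK]} condition.
\item[(ii)] There is $F\in C^\infty([-K,K]^2;(0,\infty)^\V)$ such that, for every $T>0$, the function \eqref{ss} solves the discrete Boltzmann equation \eqref{dbe} in the region
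\[
0\leq t<T,\qquad |x_1|\leq K(T-t),\qquad |x_2|\leq K(T-t).
\]
\end{itemize}
\end{theorem}

\begin{theorem}[Blow-up from localized data]\label{thm2}
Consider the model of Theorem \ref{thm1}. For every Maxwellian $M$ and every $\delta>0$, there is a positive datum $f_0$ with $f_0-M\in C_c^\infty(\R^d)$ and
\[
\|f_0-M\|_{L^1}+\sum_{v\in\V}\int_{\R^d}\Big(f_{0,v}\log\frac{f_{0,v}}{M_v}-f_{0,v}+M_v\Big)dx<\delta ,
\]
whose solution satisfies
\[
T^*<\delta,\qquad \lim_{t\to T^*}\|f(t)\|_{L^\infty}=\infty .
\]
Given $2\leq p<\infty$ and $-\frac dp\leq\sigma<\frac dp-1$, one can also require $\|f_0-M\|_{\dot B^{\sigma}_{p,\infty}}<\delta$.
\end{theorem}

The results of \cite{SXZ} assume, in addition to an entropy and [SK], that $A^i_{1,1}=0$. This further assumption does not prevent blow-up.

\begin{theorem}[A model with $A^i_{1,1}=0$]\label{thm3}
Let $d\geq2$. There are rates on a cube $\{-K,\dots,K\}^d$, positive on all reactions, for which \eqref{dbe} has an entropy, satisfies {\rm[SK]}, and has $A^i_{1,1}=0$ at every equilibrium. For this system, Theorem \ref{thm1}{\rm(ii)} and the conclusions of Theorem \ref{thm2} remain true.
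\end{theorem}

\begin{remark}
We add some comments on the scope of these results.
\begin{itemize}
\item Small smooth perturbations of a Maxwellian are global for both models \cite{Y,KY}. By Theorem \ref{thm3}, the smallness assumption of \cite[Theorem 4.1]{SXZ} cannot be removed, even for linear fluxes and a quadratic source. Nor can it be replaced by smallness of the relative entropy, or of the norms $\dot B^\sigma_{p,\infty}$ that govern the decay rates in that paper.
\item The singularity is not a shock. The densities themselves become infinite, although mass, momentum and energy are conserved in every collision of Theorem \ref{thm1}.
\item The kernel is constructed for the purpose. Its rates have very different sizes, no rotational or Galilean symmetry is claimed, and $K$ is very large. The theorems show that there is no global existence theorem for general discrete Boltzmann equations with $d\geq2$. They do not decide the question for the Broadwell model or for the continuous Boltzmann equation.
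\item We do not claim that the blow-up is stable. In Theorem \ref{thm2}, the first singularity may occur outside the self-similar region, before the time $T$ in \eqref{ss}.
\end{itemize}
\end{remark}

\noindent\textbf{Proof of Theorem \ref{thm1}.}
Apply Proposition \ref{propmain} with $B_\Gamma=\theta_0$ on collisions and $B_\Gamma=0$ on the other reactions. Put $K=4/h$. Dividing the velocities and the variable $y$ by $h$ preserves \eqref{coll} and \eqref{prof}. This gives a smooth positive solution $F$ of \eqref{prof} on $[-K,K]^2$, with $\V=\{-K,\dots,K\}^d$. For the function \eqref{ss}, with $y=-\bar x/(T-t)$,
\[
\partial_tf_v+v\cdot\nabla f_v=\frac{\T_vF_v(y)}{(T-t)^2}=\frac{Q_v(F(y))}{(T-t)^2}=Q_v(f).
\]
This proves (ii). Part (i) follows from Section \ref{sec2} and Lemma \ref{lemSK}(i).\hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{thm2}.}
Extend $F$ smoothly and positively to a neighborhood of $[-K,K]^2$. Choose $\chi\in C_c^\infty(\R^d;[0,1])$ equal to $1$ on $[-K,K]^d$ and supported where $F(-\bar x)$ is defined. For $\lambda\geq2$, set
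\[
f_0(x)=\lambda\chi(\lambda x)F(-\lambda\bar x)+\big(1-\chi(\lambda x)\big)M,\qquad T=\frac1\lambda .
\]
This datum is smooth and positive. It agrees with \eqref{ss} on the base of the cone
\[
\mathcal C=\big\{(t,x):0\leq t<T,\ \max_i|x_i|\leq K(T-t)\big\}.
\]
Since $|v_i|\leq K$, backward characteristics starting in $\mathcal C$ remain in $\mathcal C$. Integration along them and Gr\"onwall's inequality show that the solution agrees with \eqref{ss} in $\mathcal C$ for $t<T^*$. If $T^*>T$, then $f_v(t,0)=F_v(0)/(T-t)$ would be bounded as $t\to T$, which is false. Hence $T^*\leq1/\lambda$.

The $L^1$ norm of $f_0-M$ and the relative entropy are $O(\lambda^{1-d}\log\lambda)$. Test functions belong to $\dot B^\sigma_{p,\infty}$ for $\sigma\geq-d(1-\frac1p)$, and hence throughout the stated range. By scaling,
\[
\|f_0-M\|_{\dot B^\sigma_{p,\infty}}=O\big(\lambda^{1+\sigma-\frac dp}\big).
\]
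All these quantities tend to zero as $\lambda\to\infty$.\hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{thm3}.}
Apply Proposition \ref{propmain} with $B_\Gamma=\theta_0$ for every reaction, and use Lemma \ref{lemSK}(ii). The two preceding proofs are otherwise unchanged.\hfill$\Box$

\appendix
\section{Analysis tools for the self-similar transport operator}\label{appA}

The operators $\T_v$ and $\I_v$ depend only on $\bar v$, so it is enough to consider points $c\in\Omega$.

\begin{lemma}\label{lemA}
Let $c\in\Omega$.
\begin{itemize}
\item[(i)] The operators $\T_c$ and $\I_c$ are inverse to each other on $C^\infty(\Omega)$. They preserve each $\mathcal P_n$, and
\begin{equation}\label{A1}
[\I_cg]_l\leq\frac1{l+1}[g]_l\qquad(l\geq0).
\end{equation}
\item[(ii)] If $z\in C^1(\Omega)$ attains its minimum at $y$, then $(y-c)\cdot\nabla z(y)\leq0$. The opposite inequality holds at a maximum.
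\item[(iii)] Let $\beta\in C^\infty(\Omega)$ be positive, and let $\delta>0$. For each $g\in C^\infty(\Omega)$, the equation $(\delta\T_c+\beta)z=g$ has a unique smooth solution. It satisfies
\[
\|z\|_l\leq C_l\|g\|_l\quad(l\geq0),\qquad [z]_l\leq\frac{[g]_l}{\min\beta}+C_l\|g\|_{l-1}\quad(l\geq1),
\]
where $C_l$ depends only on $l$ and $\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $y_s=c+s(y-c)$, which belongs to $\Omega$ for $0\leq s\leq1$. We have $(\T_cz)(y_s)=\frac{d}{ds}\big(s\,z(y_s)\big)$ and $\partial^\alpha\I_cg(y)=\int_0^1s^{|\alpha|}(\partial^\alpha g)(y_s)\,ds$. These identities give (i). Part (ii) follows by differentiating $z(y_s)$ at $s=1$.

For (iii), integration along the segment gives
\[
z(y)=\frac1\delta\int_0^1\exp\Big(-\frac1\delta\int_s^1\beta(y_\tau)\,\frac{d\tau}\tau\Big)g(y_s)\,ds .
\]
The exponent is nonpositive, and its $y$-derivatives of positive order are bounded uniformly in $s$. Hence $z$ is smooth. For $|\alpha|=l$, differentiation of the equation gives
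\[
\big(\delta(1+l)+\beta\big)\partial^\alpha z+\delta(y-c)\cdot\nabla\partial^\alpha z=\partial^\alpha g-[\partial^\alpha,\beta]z .
\]
Evaluate this identity where $|\partial^\alpha z|$ is largest, and use (ii). We obtain
\[
(\min\beta)\,[z]_l\leq[g]_l+C_l\|z\|_{l-1},
\]
where the last term is absent for $l=0$. Induction on $l$ proves both estimates.
\end{proof}

\end{document}
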